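\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{colon}{9pt}{9pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}{\noindent{\bf Proof:}}{\ $\blacksquare$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\db}{\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{center}
{\LARGE\bf Removable singularities\\[3mm] of hyperk\"ahler metrics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
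{\bf Abstract}\\
Let $M$ be a complex manifold of dimension $2n\geq 4$, and $Z\subset M$ a
complex subvariety of dimension less than $n$. We prove that every
hyperk\"ahler metric on $M\setminus Z$ extends to a smooth hyperk\"ahler
metric on $M$. The result is local, and nothing is assumed about the metric,
its potential or its curvature near $Z$. Both bounds on the dimensions are
sharp. For Ricci-flat K\"ahler metrics, the same statement fails even when
$Z$ is a point. We also remove totally real submanifolds and symplectic
submanifolds of codimension at least 4. On a compact irreducible
hyperk\"ahler manifold, we give a necessary and sufficient condition for
extension across any subvariety of codimension at least 3.
\end{quote}

{\small\tableofcontents}

\section{Introduction}

A holomorphic function extends across a subvariety of codimension 2, whatever
its behaviour near that subvariety is allowed to be. A harmonic function need
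not extend across a point, unless its growth is restricted. Einstein metrics,
including Ricci-flat K\"ahler ones, behave in this respect like harmonic
functions. We show that hyperk\"ahler metrics of real dimension at least 8
behave like holomorphic functions, and we find the exact dimension below which
all subvarieties are removable.

\subsection{Singularities of Einstein metrics}

The removable singularity problem asks when an Einstein metric defined outside
a small closed set extends across that set. For isolated singularities, the
classical answers assume an integral bound on the curvature, together with
non-collapsing or a Sobolev inequality (\cite{BKN}, \cite{SY}). Non-isolated
singularities are studied in \cite{AS}. In K\"ahler geometry, Li and Tian
\cite{LT} and Guenancia, Pan and P\u{a}un \cite{GPP} prove the regularity of
weak K\"ahler--Einstein metrics at orbifold points of compact varieties; there
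the metric comes from a global Monge--Amp\`ere equation and has bounded
potentials.

The theorems of this kind known to us all start from some control of the
metric near the singular set. For K\"ahler--Einstein metrics, such control is
needed. Calabi's metric on the canonical bundle of $\PP^{N-1}$ (\cite{Ca}),
pulled back to $\C^N\setminus 0$, is a Ricci-flat K\"ahler metric which does
not extend to $\C^N$. This works for every $N\geq 2$.

\subsection{Singularities of hyperk\"ahler metrics}

A hyperk\"ahler metric on a complex manifold $(M,I)$ is a K\"ahler metric,
given together with parallel orthogonal complex structures $J$, $K$ such that
$IJ=-JI=K$. It determines a holomorphic symplectic form $\Omega$. We write
$\Ha^s$ for the $s$-dimensional Hausdorff measure. Our main result removes
singularities with no hypothesis on the metric.

\begin{theorem}\label{intro-main}
Let $M$ be a complex manifold, $\dim_\C M=2n\geq4$, and $Z\subset M$ a closed
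subset with $\Ha^{2n-1}(Z)=0$, for instance a complex subvariety with
$\dim_\C Z<n$. Then every hyperk\"ahler metric on $M\setminus Z$ extends to a
smooth hyperk\"ahler metric on $M$.
\end{theorem}

\begin{proof} See Theorem \ref{main}. \end{proof}

The statement is false for $n=1$, and it is false for subvarieties of
dimension $n$ (Subsection \ref{examples}). The manifold $M$ is not assumed to
be K\"ahler; this is a part of the conclusion.

Much larger sets can be removed if their position with respect to $\Omega$ is
taken into account. In the next theorem, the metric is understood to have the
given $\Omega$ as its symplectic form.

\begin{theorem}\label{intro-sub}
Let $(M,\Omega)$ be a holomorphic symplectic manifold, $\dim_\C M=2n\geq4$,
and $Z\subset M$ a closed smooth real submanifold. Assume that no tangent
space of $Z$ contains an $\Omega$-isotropic complex subspace of dimension
$n-1$. Then every hyperk\"ahler metric on $M\setminus Z$ extends to $M$.
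\end{theorem}

\begin{proof} See Theorem \ref{sub}. \end{proof}

This covers totally real submanifolds, and complex symplectic submanifolds of
codimension at least 4. It implies that a hyperk\"ahler metric on the smooth
part of an orbifold which is smooth in codimension 2 is always an orbifold
metric (Corollary \ref{orbi}). Compactness and bounded potentials are not
needed for this.

On compact manifolds, we can treat all subvarieties of codimension at least 3.

\begin{theorem}\label{intro-compact}
Let $M$ be a compact irreducible hyperk\"ahler manifold, and $Z\subset M$ a
complex subvariety of codimension at least 3. A hyperk\"ahler metric on
$M\setminus Z$ extends to $M$ if and only if the class of its K\"ahler form
has positive degree on each rational curve contained in $Z$.
\end{theorem}

\begin{proof} See Theorem \ref{compact}. \end{proof}

We use $(1,1)$-forms which are positive modulo $SU(2)$-invariant forms.
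Verbitsky \cite{V} used this positivity to prove the polystability of
reflexive sheaves carrying a singular hyperholomorphic connection, with no
integrability assumption on the curvature. The corresponding class of
functions was studied by Alesker and Verbitsky \cite{AV}. In these works the
quaternionic structure is smooth and given in advance. Here it is the unknown,
and it may degenerate near $Z$ at any rate. We therefore need maximum
principles which hold for all quaternionic structures compatible with $\Omega$
at once. For Theorem \ref{intro-main}, such a principle comes from a closed
positive current on coisotropic slices of dimension $n+1$. These slices meet
$Z$, and the main step is to show that a certain residue along $Z$ vanishes.

\subsection{Contents}

\begin{itemize}
\item Section \ref{linear} contains the linear algebra of quaternionic
structures with a fixed symplectic form.
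\item In Section \ref{removable} we reduce the extension problem to a bound on
the Laplacian of the K\"ahler potential, state the main theorem, and show that
it is sharp.
\item Theorems \ref{intro-sub} and \ref{intro-compact} are proved in Sections
\ref{maxsec} and \ref{compactsec}. The later sections do not depend on these
two.
\item In Section \ref{slices} we construct the slices and the positive
current, and in Section \ref{residue} we prove that the residue vanishes.
\item Section \ref{final} completes the proof of the main theorem.
\end{itemize}

\section{Hyperk\"ahler structures and positivity}\label{linear}

For a quaternionic Hermitian structure $(g,I,J,K)$ on a real vector space of
dimension $4n$, we put
\[
\omega=g(I\cdot,\cdot),\quad \omega_J=g(J\cdot,\cdot),\quad
\omega_K=g(K\cdot,\cdot),\quad \Omega=\omega_J+i\omega_K .
\]
Types of forms always refer to $I$. In suitable complex coordinates,
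\begin{equation}\label{standard}
\omega=\frac i2\sum_{j=1}^{2n}dz_j\wedge d\bar z_j,\qquad
\Omega=\sum_{k=1}^n dz_{2k-1}\wedge dz_{2k}.
\end{equation}

\begin{definition}
Let $(V,I,\Omega)$ be a complex symplectic vector space. A $(1,1)$-form
$\omega$ is {\bf adapted} to $\Omega$ if the pair $(\omega,\Omega)$ comes from
a quaternionic Hermitian structure on $V$ in this way.
\end{definition}

The adapted form determines $g$, $J$ and $K$. By \eqref{standard}, there are
positive constants $a_n$, $b_n$ such that every adapted form satisfies
\begin{equation}\label{volume}
\omega^2\wedge(\Omega\wedge\bar\Omega)^{n-1}=a_n(\Omega\wedge\bar\Omega)^n,
\qquad \omega^{2n}=b_n(\Omega\wedge\bar\Omega)^n .
\end{equation}

For a real $(1,1)$-form $\eta$ and a real vector $v$, write
$\eta[v]=\eta(v,Iv)$. We set $dd^c=i\partial\db$. In holomorphic coordinates,
\begin{equation}\label{levi}
(dd^cf)[v]=\tfrac12\bigl(D^2f(v,v)+D^2f(Iv,Iv)\bigr).
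\end{equation}

\begin{definition}
Fix a quaternionic Hermitian structure. A real $(1,1)$-form $\eta$ is
{\bf q-positive} if $\eta[v]+\eta[Jv]\geq0$ for all $v$. It is {\bf strictly
q-positive} if the inequality is strict for $v\neq0$.
\end{definition}

Positive forms are q-positive. In the language of \cite{V}, a form is
q-positive when its component of $SU(2)$-weight 2 is positive.

\begin{lemma}\label{difference}
Let $\omega$ and $\omega'$ be adapted to the same $\Omega$. Then
$\omega'-\omega$ is q-positive for the structure defined by $\omega$.
\end{lemma}

\begin{proof}
Let $(g,J)$ and $(g',J')$ be the two structures. The forms $g(J\cdot,\cdot)$
and $g'(J'\cdot,\cdot)$ are both equal to $\operatorname{Re}\Omega$. Hence
\[
\omega[v]+\omega[Jv]=2g(Jv,Jv)=2g'(J'v,Jv)\leq |v|_{g'}^2+|Jv|_{g'}^2 .
\]
The right hand side is $\omega'[v]+\omega'[Jv]$.
\end{proof}

The next lemma compares a quaternionic structure with a fixed Hermitian
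metric. It involves no constants depending on the structure.

\begin{lemma}\label{frame}
Let $(V,g,I,J,K)$ be a quaternionic Hermitian space, $H\subset V$ a subspace
of quaternionic dimension $k$, and $h$ any Hermitian metric on $(V,I)$. Then
$H$ contains an $\Omega$-isotropic complex subspace with an $h$-unitary basis
$e_1,\dots,e_k$ such that $|Je_j|_h\leq1$ for all $j$.
\end{lemma}

\begin{proof}
Let $e_1$ maximize $|v|_h/|v|_g$ on $H\setminus0$, and normalize it by
$|e_1|_h=1$. Since $|Je_1|_g=|e_1|_g$, we have $|Je_1|_h\leq1$. Let $H_1$ be
the $g$-orthogonal complement in $H$ of the quaternionic line through $e_1$.
Then $\Omega(e_1,H_1)=0$. The vectors $e_1$ and $Ie_1$ are eigenvectors of
$h|_H$ with respect to $g|_H$, so they are also $h$-orthogonal to $H_1$.
Continue by induction in $H_1$.
\end{proof}

\section{Removable sets}\label{removable}

\subsection{Thin sets and K\"ahler potentials}\label{setup}

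\begin{definition}
A closed subset $Z$ of a complex manifold of dimension $2n$ is {\bf thin} if
$\Ha^{4n-3}(Z)=0$.
\end{definition}

We need three classical results.

\begin{theorem}\label{classical}
Let $Z$ be a closed subset of a complex manifold $M$ of dimension $N$.
\begin{description}
\item[(i)] If $\Ha^{2N-2}(Z)=0$, then holomorphic functions on $M\setminus Z$
extend to $M$.
\item[(ii)] If $\Ha^{2N-3}(Z)=0$, then a closed positive $(1,1)$-current on
$M\setminus Z$ has locally finite mass near $Z$, and its extension by zero is
closed.
\item[(iii)] Let $\varphi$ be plurisubharmonic on $M$ and locally bounded on
$M\setminus Z$, and let $\Ha^{2N-2q+1}(Z)=0$ for some $q\leq N$. Then, for
$1\leq p\leq q$, the current $\varphi(dd^c\varphi)^{p-1}$ has locally finite
mass, and $(dd^c\varphi)^p:=dd^c\bigl(\varphi(dd^c\varphi)^{p-1}\bigr)$ is a
closed positive current.
\end{description}
\end{theorem}

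\begin{proof}
For (i) see \cite{Sh}, for (ii) see \cite{Ha}, and for (iii) see
\cite[Ch.~III, Theorem 4.5]{De}.
\end{proof}

Consider a hyperk\"ahler metric on $M\setminus Z$, where $Z$ is thin. By (i),
the form $\Omega$ extends to $M$. The extension is non-degenerate, because
otherwise $\Omega^n$ would vanish on a hypersurface contained in $Z$. By the
Darboux theorem, each point of $Z$ is the centre of a coordinate ball
$B\subset\C^{2n}$ in which $\Omega$ is given by \eqref{standard}. By (ii), the
K\"ahler form $\omega$ is locally integrable on $B$ and closed as a current.
Therefore
\[
\omega=dd^c\varphi\quad\text{on }B,
\]
where $\varphi$ is plurisubharmonic on $B$ and smooth on $B\setminus Z$.

We keep this notation in all local arguments. The symbols $|\cdot|$ and
$\Delta$ refer to the Euclidean metric of $B$. Since $\Omega$ is constant, the
values $\omega(z)$, $z\in B\setminus Z$, are all adapted to the same
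symplectic form. At a point $z$, q-positivity always refers to the structure
defined by $\omega(z)$.

\begin{proposition}\label{regularity}
Assume that $\Delta\varphi$ is bounded on $U\setminus Z$, where $U\subset B$
is open. Then the metric extends to a smooth hyperk\"ahler metric on $U$.
\end{proposition}

\begin{proof}
The current $dd^c\varphi$ has no mass on $Z$, so $\Delta\varphi\in
L^\infty(U)$ in the sense of distributions. Hence $\varphi\in W^{2,p}_{loc}$
for all $p<\infty$. By \eqref{volume}, the positive matrix
$\Phi=(\varphi_{j\bar k})$ has constant non-zero determinant almost
everywhere. Its trace is bounded, so its eigenvalues lie between two positive
constants.

We pass to a uniformly elliptic equation, as in \cite{W}. The minimum of
$\Tr(A\Phi)$ over positive Hermitian matrices $A$ with $\det A=1$ equals
$2n(\det\Phi)^{1/2n}$, and it is attained at a multiple of $\Phi^{-1}$. Thus,
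for some compact set $\mathcal A$ of positive definite matrices,
\[
\min_{A\in\mathcal A}\Tr(A\Phi)=\mathrm{const}\quad\text{almost everywhere.}
\]
This equation is concave and uniformly elliptic. A solution in $W^{2,p}$,
$p>4n$, is a viscosity solution (\cite{Li}), hence it is of class
$C^{2,\alpha}$ by the Evans--Krylov theorem (\cite[Theorem 6.6]{CC}). Schauder
theory for the equation $\det\Phi=\mathrm{const}$ now shows that $\varphi$ is
smooth. So $g$ extends to a smooth K\"ahler metric. The tensors $J$ and $K$
are determined algebraically by $g$ and $\Omega$, and they extend as well. By
continuity, they are parallel and satisfy the quaternionic relations.
\end{proof}

\subsection{The extension theorem}

\begin{theorem}\label{main}
Let $M$ be a complex manifold, $\dim_\C M=2n\geq4$, and $Z\subset M$ a closed
subset with $\Ha^{2n-1}(Z)=0$. Then every hyperk\"ahler metric on
$M\setminus Z$ extends to a smooth hyperk\"ahler metric on $M$.
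\end{theorem}

\begin{proof} The proof is completed in Section \ref{final}. \end{proof}

\subsection{Sets which are not removable}\label{examples}

\begin{example}\label{EH}
Pull back the Eguchi--Hanson metric (\cite{EH}, \cite{Ca}) along the double
cover $\C^2\setminus0\to T^*\PP^1\setminus\PP^1$. The diameters of small
spheres around $0$ do not tend to zero, so the metric does not extend. Thus
Theorem \ref{main} fails for $n=1$. Taking the product with a flat factor, we
see that a symplectic submanifold of codimension 2 need not be removable, for
any $n$.
\end{example}

\begin{example}\label{flop}
Let $V=\C^{n+1}$, $n\geq2$. The complements of the zero sections in
$T^*\PP(V)$ and in $T^*\PP(V^*)$ are both identified with the set of non-zero
tensors $x\otimes\xi\in V\otimes V^*$ satisfying $\xi(x)=0$. This is Mukai's
flop \cite{Mu}. Restrict Calabi's hyperk\"ahler metric \cite{Ca} from
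$T^*\PP(V^*)$ to this set. Fix $x\neq 0$ and a path $\xi_s$ of non-zero
covectors vanishing on $x$, with $[\xi_0]\neq[\xi_1]$. As $t\to0$, the length
of the path $t\,x\otimes\xi_s$ stays bounded away from zero. In any smooth
metric on $T^*\PP(V)$, this length would tend to zero. So the metric does not
extend across the $n$-dimensional submanifold $\PP(V)\subset T^*\PP(V)$.
\end{example}

\section{The maximum principle and removable submanifolds}\label{maxsec}

\subsection{The trace of the metric}

We use the notation of Subsection \ref{setup}.

\begin{lemma}\label{trace}
The form $dd^c(\Delta\varphi)$ is q-positive on $B\setminus Z$.
\end{lemma}

\begin{proof}
Let $a$ run through a real orthonormal basis of $\C^{2n}$. Then
\[
dd^c(\Delta\varphi)(z)=\sum_a\lim_{t\to0}
\frac{\bigl(\omega(z+ta)-\omega(z)\bigr)+\bigl(\omega(z-ta)-\omega(z)\bigr)}{t^2}.
\]
Each difference is q-positive at $z$, by Lemma \ref{difference}.
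\end{proof}

\begin{lemma}\label{maxprinciple}
Let $B_r\Subset B$ be a ball, $\psi$ a smooth function near $\bar B_r$, and
$t$ a regular value of $\psi$. Assume that $G=\bar B_r\cap\{\psi\geq t\}$ is
non-empty and disjoint from $Z$. Assume also that, at each point of $G$, every
quaternionic hyperplane contains a vector $e$ with
\begin{equation}\label{goodvector}
(dd^c\psi)[e]+(dd^c\psi)[Je]>0 .
\end{equation}
Then the maximum of $\Delta\varphi$ on $G$ is attained on $G\cap\partial B_r$.
\end{lemma}

\begin{proof}
It suffices to prove this for $u=\Delta\varphi+\varepsilon|z|^2$,
$\varepsilon>0$. The form $dd^cu$ is strictly q-positive. Suppose that $u|_G$
attains its maximum at a point $y\in B_r$.

If $\psi(y)=t$, then $du+\lambda\,d\psi=0$ at $y$ for some $\lambda\geq0$, and
$D^2(u+\lambda\psi)\leq0$ on the real hyperplane $\ker d\psi$. If $\psi(y)>t$,
the same inequality holds on the whole tangent space, with $\lambda=0$. A real
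hyperplane contains a quaternionic hyperplane. So in both cases \eqref{levi}
gives a quaternionic hyperplane $H$ on which $dd^c(u+\lambda\psi)\leq0$. This
is impossible for the vector $e\in H$ given by \eqref{goodvector}, because
$(dd^cu)[e]+(dd^cu)[Je]>0$.
\end{proof}

\subsection{Submanifolds and orbifolds}

\begin{theorem}\label{sub}
Let $(M,\Omega)$ be a holomorphic symplectic manifold, $\dim_\C M=2n\geq4$,
and $Z\subset M$ a closed smooth real submanifold. Assume that no tangent
space of $Z$ contains an isotropic complex subspace of dimension $n-1$. Then
every hyperk\"ahler metric on $M\setminus Z$ with symplectic form $\Omega$
extends to $M$.
\end{theorem}

\begin{proof}
Put $W=T_zZ\cap IT_zZ$. A complex subspace of dimension $d$ contains an
isotropic subspace of dimension $\lceil d/2\rceil$. Hence
$\dim_\C W\leq2n-4$, and $\dim_{\mathbb R}Z\leq2n+\dim_\C W\leq4n-4$. So $Z$
is thin, and we can work in a ball $B$ centred at a point of $Z$, as in
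Subsection \ref{setup}.

Let $f_1,\dots,f_m$ be real defining functions of $Z$ near $0$, with
independent differentials, and put $\rho=\sum f_k^2$. At the origin,
$dd^c\rho$ is a positive form with kernel $W$. Consider the compact set of
tuples $(e_j,e_j')_{1\leq j\leq n-1}$, where $(e_j)$ is a Euclidean unitary
basis of an isotropic subspace and $|e_j'|\leq1$. By assumption, some $e_j$
lies outside $W$. Therefore
\[
\sum_{j}\bigl((dd^c\rho)[e_j]+(dd^c\rho)[e_j']\bigr)\geq c>0
\]
for all such tuples. This holds at the origin, and then, with a smaller $c$,
on some ball $\bar B_r$ centred at $0$.

Fix $A>4(n-1)/c$. For $x\in B_{r/2}\setminus Z$, put
\[
\psi(z)=A\rho(z)-|z-x|^2 .
\]
Since $(dd^c|z|^2)[v]=2|v|^2$, we have
$\sum_j\bigl((dd^c\psi)[e_j]+(dd^c\psi)[e_j']\bigr)>0$ on $\bar B_r$. Given a
quaternionic hyperplane at a point of $\bar B_r\setminus Z$, choose $e_j$ in
it by Lemma \ref{frame}, and put $e_j'=Je_j$. Then one of the $e_j$ satisfies
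\eqref{goodvector}.

We have $\psi(x)>0$, so $\psi$ has a regular value $t$ with $0<t<\psi(x)$. The
set $G=\bar B_r\cap\{\psi\geq t\}$ contains $x$ and does not meet $Z$. Its
intersection with $\partial B_r$ lies in
\[
\Gamma=\partial B_r\cap\{A\rho\geq r^2/4\}.
\]
This is a compact subset of $B\setminus Z$ which does not depend on $x$. By
Lemma \ref{maxprinciple}, $\Delta\varphi(x)\leq\max_\Gamma\Delta\varphi$. Now
apply Proposition \ref{regularity}.
\end{proof}

By Example \ref{EH}, the number $n-1$ in this theorem cannot be replaced by
$n$.

\begin{corollary}\label{orbi}
Let $X$ be a complex space with quotient singularities, whose singular set has
codimension at least 3. Then every hyperk\"ahler metric on the smooth part of
$X$ is an orbifold metric.
\end{corollary}

\begin{proof}
Near a singular point, $X=B/G$, where the finite group $G$ acts linearly, and
freely outside a set of codimension at least 3. Pull the metric back. Its
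symplectic form extends to a $G$-invariant symplectic form on $B$. The fixed
set of a non-trivial subgroup is then a symplectic submanifold, so its
codimension is at least 4. Isotropic subspaces of its tangent spaces have
dimension at most $n-2$. Stratify the non-free locus by stabilizers, and apply
Theorem \ref{sub} to the strata in the order of decreasing dimension.
\end{proof}

\begin{remark}
Let $Z$ be a complex submanifold of codimension $c\geq2$, and suppose that
$\Omega$ has constant rank $2s$ on the symplectic orthogonal of $TZ$. Maximal
isotropic subspaces of $TZ$ have dimension $n-s$. For $s\geq2$, the
submanifold is removable by Theorem \ref{sub}. For $s=0$ it is coisotropic,
and the product of Example \ref{flop} with a flat factor shows that it need
not be removable. For $s=1$ it is removable when $c>n\geq2$ (Theorem
\ref{main}), and need not be when $c=2$ (Example \ref{EH}). We do not settle
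the local problem in the remaining case $s=1$, $3\leq c\leq n$. On compact
irreducible hyperk\"ahler manifolds, this case is covered by the next section.
\end{remark}

\section{Compact hyperk\"ahler manifolds}\label{compactsec}

Let $M$ be a compact irreducible hyperk\"ahler manifold of complex dimension
$2n$. Thus $M$ is K\"ahler and simply connected, and $H^{2,0}(M)$ is spanned
by a symplectic form $\Omega$. On $H^{1,1}(M,\mathbb R)$, the
Beauville--Bogomolov form is a positive multiple of
\[
q(\alpha)=\int_M\alpha^2\wedge(\Omega\wedge\bar\Omega)^{n-1}.
\]
The {\bf positive cone} is the component of $\{q>0\}$ which contains the
K\"ahler classes.

\begin{theorem}\label{global}
Let $M$ be as above.
\begin{description}
\item[(i)] $\int_M\alpha^{2n}=c_M\,q(\alpha)^n$, for a constant $c_M>0$.
\item[(ii)] A class in the positive cone is K\"ahler if and only if it has
positive degree on all rational curves.
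\item[(iii)] Let $\alpha$ be a K\"ahler class, and $\mu$ a smooth volume form
of total mass $\int_M\alpha^{2n}$. Then $\alpha$ contains exactly one closed
positive current whose non-pluripolar Monge--Amp\`ere measure is $\mu$, and
this current is a K\"ahler form.
\end{description}
\end{theorem}

\begin{proof}
Part (i) is due to Beauville and Fujiki (\cite{Be}, \cite{Fu}), and (ii) to
Huybrechts and Boucksom (\cite{Hu}, \cite{Bo}). In (iii), existence is Yau's
theorem \cite{Y}. Uniqueness is due to Dinew; see \cite[Theorem A]{BEGZ}.
\end{proof}

\begin{theorem}\label{compact}
Let $n\geq2$, and let $Z\subset M$ be a complex subvariety of codimension at
least 2. Assume that $\Omega^{n-1}$ restricts to zero on each component of
codimension 2. Consider a hyperk\"ahler metric on $M\setminus Z$, and let
$\alpha$ be the class of its K\"ahler form $\omega$, extended as a current.
Then the metric extends to $M$ if and only if $\alpha\cdot C>0$ for all
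rational curves $C\subset Z$.
\end{theorem}

\begin{proof}
The condition is clearly necessary. To prove the converse, take for $\Omega$
the symplectic form of the given metric; it extends to $M$. Let $T$ be the
extension of $\omega$. By Theorem \ref{classical} (iii), the closed positive
current $T^2$ is defined. It represents $\alpha^2$. By the Skoda--El Mir
theorem and the support theorem (\cite[Ch.~III, \S2]{De}), its part carried by
$Z$ is a combination of the integration currents over the components of
codimension 2. These currents vanish on $(\Omega\wedge\bar\Omega)^{n-1}$. So
\eqref{volume} gives
\[
q(\alpha)=\int_{M\setminus Z}\omega^2\wedge(\Omega\wedge\bar\Omega)^{n-1}
=a_n\int_M(\Omega\wedge\bar\Omega)^n .
\]

Let $\omega_0$ be the K\"ahler form of a smooth hyperk\"ahler metric on $M$,
rescaled so that it is adapted to $\Omega$. Then $q([\omega_0])=q(\alpha)$,
again by \eqref{volume}. From Theorem \ref{global} (i) we obtain
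\begin{equation}\label{fullmass}
\int_M\alpha^{2n}=\int_M\omega_0^{2n}=b_n\int_M(\Omega\wedge\bar\Omega)^n .
\end{equation}
We have $q(\alpha)>0$ and
$\int_MT\wedge\omega_0\wedge(\Omega\wedge\bar\Omega)^{n-1}>0$, so $\alpha$
lies in the positive cone. If an irreducible curve $C$ is not contained in
$Z$, then $T$ pulls back to a non-zero positive measure on its normalization,
and $\alpha\cdot C>0$. Hence $\alpha$ is K\"ahler, by Theorem \ref{global}
(ii). The non-pluripolar Monge--Amp\`ere measure of $T$ is
$b_n(\Omega\wedge\bar\Omega)^n$. By \eqref{fullmass} and Theorem \ref{global}
(iii), $T$ is a K\"ahler form. Proposition \ref{regularity} completes the
proof.
\end{proof}

\section{Positive currents on coisotropic slices}\label{slices}

From now on we assume that $n\geq2$ and $\Ha^{2n-1}(Z)=0$. In particular, $Z$
is thin. We work in the ball $B$ of Subsection \ref{setup}.

\subsection{The choice of slices}

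\begin{lemma}\label{slice}
There are a coisotropic complex subspace $S\subset\C^{2n}$ of dimension $n+1$
and an arbitrarily small $r>0$ such that $S\cap\{|z|=r\}$ does not meet $Z$.
\end{lemma}

\begin{proof}
By Eilenberg's inequality (\cite[2.10.25]{Fe}), for almost all small $r$ the
sphere $\Sigma=\{|z|=r\}$ satisfies $\Ha^{2n-2}(Z\cap\Sigma)=0$. Fix such an
$r$, and a coisotropic subspace $S_0$ of dimension $n+1$. The compact group
$G=Sp(n)$ preserves $\Omega$ and acts transitively on $\Sigma$. So the action
map
\[
G\times(S_0\cap\Sigma)\longrightarrow\Sigma
\]
is a submersion, with fibres of dimension $\dim G-(2n-2)$. The preimage of $Z$
therefore has zero $\Ha^{\dim G}$-measure. Its projection to $G$ misses some
element $\gamma$, and we take $S=\gamma S_0$.
\end{proof}

Choose unitary coordinates $(z',w)\in\C^{n+1}\times\C^{n-1}$ in which
$S=\{w=0\}$. Lemma \ref{slice} gives a product of balls
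$D=B'\times B''\Subset B$, centred at $0$, such that
\begin{equation}\label{lateral}
Z\cap(\partial B'\times\bar B'')=\emptyset .
\end{equation}
For a smooth function $\kappa\geq0$ with compact support in $B''$, put
\[
\tau=\kappa(w)\bigwedge_{j=1}^{n-1}i\,dw_j\wedge d\bar w_j .
\]
This form is positive and closed.

\subsection{A closed positive current}

\begin{lemma}\label{lowdegree}
The currents $(dd^c\varphi)^p$ are defined on $B$ for $p\leq n+1$. For
$p\leq n$, they have no mass on $Z$.
\end{lemma}

\begin{proof}
The first assertion is Theorem \ref{classical} (iii), with $N=2n$ and $q=n+1$.
By Lelong's monotonicity formula, the mass of a closed positive
$(p,p)$-current in a ball of radius $s$ is $O(s^{4n-2p})$, locally uniformly
in the centre. Such a current has no mass on a set of zero
$\Ha^{4n-2p}$-measure. For $p\leq n$, this applies to $Z$.
\end{proof}

We define a closed current of bidimension $(1,1)$ on $D$ by
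\begin{equation}\label{T}
T=\Bigl((dd^c\varphi)^n-\frac{n(n-1)}4\,\Omega\wedge\bar\Omega\wedge
(dd^c\varphi)^{n-2}\Bigr)\wedge\tau .
\end{equation}
Polynomials in $\omega$ and $\Omega\wedge\bar\Omega$ with related positivity
properties occur as calibrations in \cite{GV}.

\begin{proposition}\label{positive}
The current $T$ is positive. If $\eta$ is strictly q-positive at a point of
$D\setminus Z$ where $\kappa>0$, then $\eta\wedge T>0$ at that point.
\end{proposition}

\begin{proof}
By Lemma \ref{lowdegree}, $T$ has no mass on $Z$, so we may work at a point of
$D\setminus Z$. The product of a form with $\tau$ depends only on its
restriction to $S$.

Let $F\subset S$ be the symplectic orthogonal of $S$. It has complex dimension
$n-1$. Denote $g$-orthogonal complements by $\perp$. A vector $v$ lies in $F$
if and only if $Jv\perp S$, so $JF=S^\perp$. Hence
\[
H:=S\cap F^\perp=(F\oplus JF)^\perp
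\]
is a quaternionic line, and $S=H\oplus F$. On $S$ we have
$\omega=\omega_H+\omega_F$, where the summands are pulled back from $H$ and
$F$. The form $\Omega|_S$ is pulled back from $H$, so
$\Omega\wedge\bar\Omega=\omega_J^2+\omega_K^2=2\omega_H^2$ on $S$. Therefore,
on $S$,
\[
\omega^n=n\,\omega_H\wedge\omega_F^{n-1}
+\binom n2\omega_H^2\wedge\omega_F^{n-2},\qquad
\Omega\wedge\bar\Omega\wedge\omega^{n-2}=2\,\omega_H^2\wedge\omega_F^{n-2}.
\]
The bracket in \eqref{T} thus restricts to $n\,\omega_H\wedge\omega_F^{n-1}$.
For a real $(1,1)$-form $\eta$ and a $g$-unit vector $e\in H$,
\[
\eta|_S\wedge\omega_H\wedge\omega_F^{n-1}
=\tfrac12\bigl(\eta[e]+\eta[Je]\bigr)\,\omega_H^2\wedge\omega_F^{n-1}.
\]
This proves both assertions.
\end{proof}

\section{Vanishing of the residue}\label{residue}

The dimension count of Lemma \ref{lowdegree} does not apply to
$(dd^c\varphi)^{n+1}$. For $n=1$, this current can indeed have mass on $Z$, as
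it does in Example \ref{EH}. For $n\geq2$, the mass is excluded by the
following algebraic identity.

Let $\Lambda$ be the contraction with the Poisson bivector of $\Omega$. In the
coordinates \eqref{standard}, $\Lambda=\sum_k\iota_{2k}\,\iota_{2k-1}$, where
$\iota_j$ is the contraction with $\partial/\partial z_j$. This operator has
bidegree $(-2,0)$ and commutes with $\db$. Together with multiplication by
$\Omega$, it generates an action of $\mathfrak{sl}_2$. In particular, it maps
forms of type $(n+1,q)$ isomorphically onto forms of type $(n-1,q)$. Denote
the inverse map by $L$. It has constant coefficients, acts on currents, and
commutes with $\db$.

Put $\theta=-i\partial\varphi$, so that $\db\theta=\omega$. Put also
$P=\Lambda(\omega^2)$. A computation in the normal form \eqref{standard} gives
$P=\frac12\bar\Omega$. Thus $P$ has constant coefficients.

\begin{lemma}\label{exact}
The form
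$\theta\wedge\omega^n-\binom{n+1}2L\bigl(P\wedge\theta\wedge\omega^{n-2}\bigr)$
is $\db$-exact on $B\setminus Z$.
\end{lemma}

\begin{proof}
Let $a=\Lambda(\theta\wedge\omega)$. This is a $(0,1)$-form with $\db a=P$.
The forms $\theta$ and $\omega$ have holomorphic degree one, so $\Lambda$ acts
on a product of such forms by contracting the factors in pairs. This gives
\[
\Lambda(\theta\wedge\omega^n)=n\,a\wedge\omega^{n-1}
+\binom n2P\wedge\theta\wedge\omega^{n-2}.
\]
Since $n\geq2$, we also have
\[
\db(a\wedge\theta\wedge\omega^{n-2})
=P\wedge\theta\wedge\omega^{n-2}-a\wedge\omega^{n-1}.
\]
Hence
\[
\Lambda(\theta\wedge\omega^n)=\binom{n+1}2P\wedge\theta\wedge\omega^{n-2}
-n\,\db(a\wedge\theta\wedge\omega^{n-2}).
\]
It remains to apply $L$.
\end{proof}

\begin{proposition}\label{noresidue}
The measure $dd^c(\varphi T)$ on $D$ has no mass on $Z$.
\end{proposition}

\begin{proof}
By \eqref{T} and Lemma \ref{lowdegree}, it suffices to show that the positive
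measure $(dd^c\varphi)^{n+1}\wedge\tau$ has no mass on $Z\cap D$.

For $1\leq p\leq n+1$, consider the current
$\Theta_p=-i\partial\bigl(\varphi(dd^c\varphi)^{p-1}\bigr)$ on $B$. It equals
$\theta\wedge\omega^{p-1}$ outside $Z$, and $\db\Theta_p=(dd^c\varphi)^p$. Put
\[
R=\Theta_{n+1}-\binom{n+1}2L(P\wedge\Theta_{n-1}).
\]
As $P$ is constant,
\[
\db R=(dd^c\varphi)^{n+1}-\binom{n+1}2L\bigl(P\wedge(dd^c\varphi)^{n-1}\bigr).
\]
By Lemma \ref{exact}, $R=\db\xi$ on $B\setminus Z$ for a smooth form $\xi$. So
$\db R$ is supported on $Z$. The second term in the last formula has no mass
on $Z$, by Lemma \ref{lowdegree}. Therefore
\[
\db R={\bf 1}_Z\,(dd^c\varphi)^{n+1}.
\]

By \eqref{lateral}, there is a smooth function $\chi(z')$, compactly supported
in $B'$, which equals 1 near $Z\cap\bar D$. The form $\db\chi\wedge\tau$ is
$\db$-closed and has compact support in $D\setminus Z$. Consequently
\[
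\int_{Z\cap D}(dd^c\varphi)^{n+1}\wedge\tau=\int_D\chi\,\db R\wedge\tau
=-\int_D\db\chi\wedge R\wedge\tau
=-\int_D\db\chi\wedge\db\xi\wedge\tau .
\]
The last integral vanishes by Stokes' theorem.
\end{proof}

\section{Extension of the metric}\label{final}

We now prove Theorem \ref{main}. Two devices are taken from the theory of
Bedford and Taylor (\cite{BT1}, \cite{BT2}): a comparison principle obtained
from Stokes' theorem, and an estimate of second derivatives by comparison of a
function with averages of its translates.

\begin{lemma}\label{comparison}
Let $v$ be a smooth plurisubharmonic function near $\bar D$. Assume that
$dd^cv-\omega$ is strictly q-positive on $D\setminus Z$, and that
$v\leq\varphi$ on $\partial B'\times\bar B''$. Then $v\leq\varphi$ on
$D\setminus Z$.
\end{lemma}

\begin{proof}
It suffices to prove this for $v-c$, with arbitrarily small constants $c>0$.
We may therefore assume that $v<\varphi$ near $\partial B'\times\bar B''$, and
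that the set $\{v=\varphi\}$ has Lebesgue measure zero.

The function $m=\max(\varphi,v)$ is plurisubharmonic and locally bounded.
Since $T$ is closed and positive, $dd^c(mT)$ is a positive measure. The
current $(m-\varphi)T$ has finite mass and compact support in $D$. So the
signed measure
\[
\nu=dd^c(mT)-dd^c(\varphi T)
\]
has compact support and total integral zero.

The measure $dd^c(\varphi T)$ is smooth outside $Z$, and it has no mass on $Z$
by Proposition \ref{noresidue}. Hence it has no mass on
$Z\cup\{v=\varphi\}$, and $\nu\geq0$ on this set. On the open set
$\{v<\varphi\}\setminus Z$, we have $\nu=0$. On the open set
$E=\{v>\varphi\}\setminus Z$, we have $\nu=(dd^cv-\omega)\wedge T$. By
Proposition \ref{positive}, this form is non-negative, and it is positive
where $\kappa>0$. Since $\int\nu=0$, the set $E$ does not meet $\{\kappa>0\}$.
The function $\kappa$ was arbitrary, so $E$ is empty.
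\end{proof}

Let $\sigma_\varepsilon$ be a standard family of radial mollifiers on
$\C^{2n}$, and put $\varphi_\varepsilon=\varphi*\sigma_\varepsilon$. For small
$\varepsilon$, this is a smooth plurisubharmonic function near $\bar D$. The
current $dd^c\varphi$ is the locally integrable form $\omega$, so for
$z\in D\setminus Z$ we have
\[
dd^c\varphi_\varepsilon(z)-\omega(z)
=\int\bigl(\omega(z-a)-\omega(z)\bigr)\,\sigma_\varepsilon(a)\,da .
\]
By Lemma \ref{difference}, this form is q-positive at $z$.

By \eqref{lateral}, $\varphi$ is smooth near the compact set
$\partial B'\times\bar B''$. Hence
$\varphi_\varepsilon-\varphi\leq C\varepsilon^2$ on this set, with $C$
independent of $\varepsilon$. Let $r_0$ be the radius of $B$. For every
$\delta>0$, Lemma \ref{comparison} applies to the function
\[
v=\varphi_\varepsilon-C\varepsilon^2+\delta(|z|^2-r_0^2).
\]
Letting $\delta\to0$, we obtain
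\[
\varphi_\varepsilon-\varphi\leq C\varepsilon^2\quad\text{on }D\setminus Z .
\]
At a point of $D\setminus Z$, the quotient
$(\varphi_\varepsilon-\varphi)/\varepsilon^2$ converges, as $\varepsilon\to0$,
to a fixed positive multiple of $\Delta\varphi$. So $\Delta\varphi$ is bounded
on $D\setminus Z$. By Proposition \ref{regularity}, the metric extends to $D$.
The centre of $D$ was an arbitrary point of $Z$, and the local extensions
agree because $M\setminus Z$ is dense. Theorem \ref{main} is proved.
$\blacksquare$

\end{document}
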